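\documentclass{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,enumerate}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\ve}{\varepsilon}
\newcommand{\sst}{\subset}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TL}{\mathrm{TL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}[defi]{Remark}
\newtheorem{nota}[defi]{Notation}
\theoremstyle{plain}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\numberwithin{equation}{section}

\title[Unclassifiable families of $A_\infty$ subfactors]{Graph planar algebras and unclassifiable families of hyperfinite $A_\infty$ subfactors}
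\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The planar algebra of a commuting square subfactor embeds into the graph planar algebra of a vertical inclusion graph. We study the converse for the Temperley-Lieb-Jones planar algebra, using squares that commute up to summable errors. For every real number $\lambda\geq 15$, we show that the hyperfinite subfactors with index $\lambda$ and Temperley-Lieb-Jones standard invariant cannot be classified by countable structures. The squares come from a second variation argument that applies to every graph of squared norm at least $8$. The subfactors are distinguished by a nonsingular equivalence relation, which we recover from their central sequences.
\end{abstract}

\maketitle

\section{Introduction}

Two questions about an irreducible subfactor of the hyperfinite II$_1$ factor have accompanied the theory since \cite{Jon83}: which values its index can take, and how much of the subfactor is remembered by its higher relative commutants. The extreme case of the second question is that of an \emph{$A_\infty$ subfactor}, whose higher relative commutants are generated by the Jones projections. Its standard invariant records nothing but the index.

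Bisch and C\'aceres \cite{BC} proved that the planar algebra of a commuting square subfactor embeds into the graph planar algebra of the first vertical inclusion graph, extending a theorem of Jones and Penneys \cite{JP}. They deduced that a hyperfinite $A_\infty$ subfactor of index $\frac{5+\sqrt{13}}{2}$ exists, and conjectured that one exists at the index of every irreducible hyperfinite subfactor.

Several advances have followed. Kitamura \cite{Kit} obtained hyperfinite $A_\infty$ subfactors at all integer indices $\geq4$. Wan and Wu \cite{WW} constructed irreducible hyperfinite subfactors of every index $\geq 16$ as limits of approximately commuting squares. The work closest to this paper is due to Bisch and Nicoara \cite{BN}. They found a continuum of hyperfinite $A_\infty$ subfactors at every integer index $\geq5$ and every real index $\geq20$, distinguished by a set of angles between central sequence algebras.

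We show that, on a larger half-line, no Borel invariant with values in real numbers, closed sets of real numbers or countable groups can be complete. Recall that an equivalence relation on a standard Borel space is \emph{classifiable by countable structures} if it is Borel reducible to isomorphism of countable structures \cite{Hjo}. Subfactors carry the Effros Borel structure. Two subfactors are \emph{stably isomorphic} if one is isomorphic to an amplification of the other.

\begin{theo}\label{main}
Let $\lambda\geq15$ be a real number, or let $\lambda=\|\Lambda\|^2+6\geq13$ for a finite connected bipartite graph $\Lambda$. The hyperfinite $A_\infty$ subfactors of index $\lambda$ are not classifiable by countable structures, either up to isomorphism or up to stable isomorphism. They fall into continuum many stable isomorphism classes.
\end{theo}

Brothier and Vaes \cite{BV} proved a result of this kind for a standard invariant of index $6$ with an intermediate subfactor. Their examples come from group actions, which are not available here.

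The first step is a converse to the embedding theorem of \cite{BC} for the smallest planar subalgebra.

\begin{theo}\label{converse}
Let $\Gamma$ be a finite connected bipartite graph with $\|\Gamma\|^2\geq8$. The Temperley-Lieb-Jones subalgebra of the graph planar algebra of $\Gamma$ is the planar algebra of a hyperfinite subfactor which is a limit of approximately commuting squares with vertical graphs $\Gamma$. Moreover, every real number $\lambda\geq8$ is the index of a hyperfinite $A_\infty$ subfactor.
\end{theo}

One would like Theorem \ref{main} at every index $>4$ of an irreducible hyperfinite subfactor. We do not prove this, and our squares are not exact. Remark \ref{limits} explains where the bounds come from.

Here is the plan of the paper, together with the ideas that we borrow. Section 2 treats limits of approximately commuting squares, in the spirit of \cite{WW}. Section 3 recalls the Gaussian model of Guionnet, Jones and Shlyakhtenko \cite{GJS}. In Section 4 we find approximate biunitaries in this model and prove Theorem \ref{converse}. The operator $\Theta$ used there is a relative of Vergnioux's edge reversal \cite{Ver}. A variational method for a single projection with scalar expectation appears in \cite{Cac}.

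In Sections 5 and 6 we build a family of subfactors and determine their central sequences. From \cite{BN} we take the idea of adding leaves to a graph, letting $\mathrm{PSL}_2(\Z)$ act on five of them through magic unitaries, and applying its spectral gap one level at a time. Section 7 concludes with Hjorth's turbulence theorem and Connes' $T$-invariant, a combination that goes back to Sasyk and T\"ornquist \cite{ST}.

\section{Subfactors and approximately commuting squares}

All graphs are finite, connected and bipartite. We write $\|\cdot\|$ for the operator norm, and $1\pm\ve$ for a number in $[1-\ve,1+\ve]$.

\begin{nota}
Let $\Gamma$ be a graph with norm $\delta_\Gamma$. Its Perron-Frobenius vector $t$ is normalized so that $\sum t_a^2=1$ over each parity. Let $X$ be the Hilbert space spanned by the edges, taken in both orientations and graded by their two endpoints. Juxtaposition of graded spaces means $(KK')_{ac}=\bigoplus_bK_{ab}\otimes K'_{bc}$, and maps preserve gradings. The \emph{cup} at a vertex $a$ is the vector
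\[ \sum_{e:a\to c}(t_c/t_a)^{1/2}\,e\otimes\bar e\in (XX)_{aa}. \]

Let $V=\bigoplus V_a$ be graded by the even vertices, with $0<\dim V_a<\infty$. Put $A^k(V)=\End(VX^k)$, with the tracial state $\tau$ proportional to $\sum_at_a\Tr_a$. These algebras form a Jones tower, with Jones projections $e_k\in A^{k+1}(V)$. The relative commutant $G_k(\Gamma)=A^0(V)'\cap A^k(V)$ is the positive $k$-box space of the graph planar algebra \cite{JP}. It contains the Temperley-Lieb algebra $\TL_k$. We call $V$ \emph{balanced} if the numbers $\dim V_a/t_a$ agree within a factor $2$.
\end{nota}

Let $\Gamma'$ be a second graph, with data $t'$ and $Y$. Let $H=\bigoplus H_{ab}$ be a finite-dimensional Hilbert space graded by the pairs $a\in\Gamma$, $b\in\Gamma'$ of equal parity, and let $L>0$. For $y\in\End(X^kHY^l)$ put
\[ \Tr(y)=(2L)^{-1}\sum_{a,b}t_at'_b\Tr(y_{ab}). \]
Bending a string with a cup or a cap is isometric for the associated norm $\|\cdot\|_2$. For $z:XH\to HY$, let $z^\vee:XH\to HY$ be obtained from $z^*$ by bending both of its strings.

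\begin{defi}
The pair $(H,z)$ is an \emph{$\ve$-connection of size $L$} if $z$ is a contraction,
\[ \|z^*z-1\|_2,\ \|zz^*-1\|_2,\ \|z-z^\vee\|_2\ \leq\ \ve, \]
and $\sum_bt'_b\dim H_{ab}=(1\pm\ve)Lt_a$ and $\sum_at_a\dim H_{ab}=(1\pm\ve)Lt'_b$ at all vertices.
\end{defi}

For $\ve=0$ this is a biunitary connection, that is, a nondegenerate commuting square. A direct sum of $\ve$-connections is an $\ve$-connection. Composing $k$ copies of $z$ gives a contraction $z_k:X^kH\to HY^k$ and a completely positive contraction
\[ \varphi:A^k(V)\to A^k(VH),\qquad \varphi(x)=z_k(x\otimes1_H)z_k^*. \]
It is $A^0(V)$-bimodular, and for $k=0$ it is a unital embedding.

\begin{lem}\label{approx}
Fix $\delta>2$. Suppose that $V$ is balanced, that $\delta_\Gamma$ and $\delta_{\Gamma'}$ are within $\ve\leq\frac12$ of $\delta$, and that $(H,z)$ is an $\ve$-connection. For contractions $x,y\in A^k(V)$, the identities
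\begin{gather*}
\varphi(xy)=\varphi(x)\varphi(y),\qquad \tau(\varphi(x))=\tau(x),\qquad \varphi(x\otimes1_X)=\varphi(x)\otimes1_Y,\\
\varphi(e_k)=e_k,\qquad \varphi(E_{A^{k-1}}(x))=E_{A^{k-1}}(\varphi(x))
\end{gather*}
hold up to $O(\ve)$ in $\|\cdot\|_2$. The constants depend only on $k$ and $\delta$.
\end{lem}

\begin{proof}
Since $V$ is balanced, tensoring with $1_V$ or adding strings increases $2$-norms by a bounded factor. Thus $z_k^*z_k$ and $z_kz_k^*$ are within $O(\ve)$ of $1$. This gives the first and third identities, and the second follows from the condition on dimensions. Applying $z_2$ to the cup of $X$ gives, after bending, $z(z^\vee)^*=1+O(\ve)$. So $z_2$ carries the cup of $X$ to that of $Y$ up to $O(\ve)$, which gives the fourth identity. The last one follows from $e_kxe_k=E_{A^{k-1}}(x)e_k$.
\end{proof}

From now on $\ve_n=4^{-n}\ve_0$, where $\ve_0>0$ is sufficiently small in terms of $\delta$. Let $\Gamma_n$, $n\geq0$, be graphs with $|\delta_{\Gamma_n}-\delta|\leq\ve_n$, and let $(H_n,z^{(n)})$ be an $\ve_n$-connection from $\Gamma_n$ to $\Gamma_{n+1}$. Choose $V_0=V'X$, where $V'$ is graded by the odd vertices and the numbers $\dim V'_c/t_c$ agree within a factor $\frac32$. Put $V_{n+1}=V_nH_n$. All $V_n$ are balanced.

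Write $A_n^k=A^k(V_n)$ and $\varphi_n:A_n^k\to A^k_{n+1}$. Map $A_n^k$ into the tracial ultraproduct of $(A^k_j)_j$ by
\[ \psi_n(x)=(\varphi_{j-1}\cdots\varphi_n(x))_j. \]
Then $\psi_{n+1}\varphi_n=\psi_n$, and $\psi_n$ satisfies the identities of Lemma \ref{approx} up to $O(\ve_n)$. Let $M^k$ be the set of $\|\cdot\|_2$-limits of sequences $\psi_n(x_n)$ with $\sup\|x_n\|<\infty$. It is a $*$-algebra. By functional calculus its contractions are limits with $\|x_n\|\leq1$, so its unit ball is complete and $M^k$ is a von Neumann algebra. Put $N=M^0$ and $M=M^1$. We identify $A_n=A_n^0$ with a subalgebra of $N$.

\begin{prop}\label{limit}
Suppose that, for each $k$, every bounded sequence $g_n\in G_k(\Gamma_n)$ with $\|\varphi_n(g_n)-g_{n+1}\|_2\to0$ satisfies $\operatorname{dist}_2(g_n,\TL_k)\to0$. Then $N\sst M$ is a hyperfinite $A_\infty$ subfactor of index $\delta^2$.
\end{prop}

\begin{proof}
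Let $y=\lim\psi_n(x_n)$ lie in $N'\cap M^k$. Then $\|[v,x_n]\|_2\to0$ uniformly over the unitaries $v\in A_n$. Averaging over these unitaries gives $g_n\in G_k(\Gamma_n)$ with $\psi_n(g_n)\to y$. Hence $\|\varphi_n(g_n)-g_{n+1}\|_2\to0$, and the hypothesis shows that
\[ N'\cap M^k=\operatorname{Alg}(1,e_1,\dots,e_{k-1}). \]
In particular $N$ and $M$ are factors.

By Lemma \ref{approx}, the tower $(M^k)$ inherits the relations $e_kxe_k=E_{M^{k-1}}(x)e_k$ for $x\in M^k$, $E_{M^k}(e_k)=\delta^{-2}$ and $M^{k+1}e_k=M^ke_k$. The algebra $A^1_0$ contains a Jones projection $e_0$, because $V_0=V'X$. Since $\ve_0$ is small, $\psi_0(e_0)$ does not commute with $e_1$. The central support of $e_1$ in $M^2$ lies in $\C1+\C e_1$, so it equals $1$. Therefore $M^2$ is the basic construction of $N\sst M$, and $[M:N]=\delta^2$ \cite{PP}.

Inductively, if $(m_i)$ is a Pimsner-Popa basis of $M^k$ over $M^{k-1}$, then $\sum m_ie_km_i^*$ is a projection of trace $1$. So $(M^k)$ is the Jones tower. Finally, $N=(\bigcup A_n)''$ is hyperfinite, and it is infinite-dimensional because the inclusion is proper and irreducible.
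\end{proof}

\section{Planar polynomials and Gaussian matrices}

We draw a map $X^kHY^l\to X^{k'}HY^{l'}$ as a \emph{box} on a horizontal line labelled $H$, with its $X$-strings bent upwards and its $Y$-strings bent downwards. To compose maps, one juxtaposes boxes and joins strings. The adjoint $b^*$ of a box $b$ is its mirror image. In particular $z^\vee$ is the mirror image of $z$, read again as a map $XH\to HY$. We sometimes write strings as upper and lower indices. A repeated index then stands for an arc, and all arcs below are noncrossing.

A \emph{letter} is a formal box, either with one upper and one lower string or with two lower strings. A \emph{planar polynomial} is a linear combination of pictures, each consisting of a row of letters and mirror images of letters, with a Temperley-Lieb diagram attached above and another attached below.

Given loop values $\delta$ and $\delta'$, the \emph{Wick expectation} $\EE$ of a picture is a sum over the noncrossing pairings of its row that match each letter with a copy of its mirror image. For each pairing, erase the letters and join the corresponding strings of paired letters. The result is a pair of Temperley-Lieb diagrams, in which an upper loop counts $\delta$ and a lower loop counts $\delta'$. Thus $\EE$ takes values in $\TL\otimes\TL$. Its coefficients are polynomials in $\delta$ and $\delta'$, and it is compatible with cyclic rotation of the row.

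We use two standard facts.

\begin{enumerate}[(F1)]
\item Let $\delta=\delta'\geq2$. Closing all strings and applying $\EE$ defines a positive trace $\Tr$, for which the letters are bounded. The weak closure of the planar polynomials in finitely many letters is a W$^*$-category with finite endomorphism algebras, and $\EE$ extends to it. This is the construction of \cite{GJS,BHP} for the product of two Temperley-Lieb categories.
\item Let $\delta=\delta_\Gamma$, $\delta'=\delta_{\Gamma'}$ and $\dim H_{ab}=(1+o(1))Lt_at'_b$, with $L\to\infty$. Substitute for the letters independent complex Gaussian maps, whose entries in degree $(a,b)$ have variance $(Lt_at'_b)^{-1}$. With probability tending to $1$ their norms stay bounded. The normalized trace over each $H_{ab}$ of a planar polynomial converges in probability to its Wick expectation. One may also insert bounded deterministic elements of $\End(H)$ that have a joint limit distribution. Each face of a pairing then contributes the limiting trace of the elements lying in it. This is asymptotic freeness of rectangular matrices; see \cite{BG,GJS}.
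\end{enumerate}

Here is the consequence of (F2) that we need. For a planar polynomial $p:XH\to HY$, put $z=p\min(1,|p|^{-1})$. Then $z$ is a contraction, $\|z-p\|_2\leq\|p^*p-1\|_2$, and $z$ is a uniform limit of planar polynomials on bounded sets.

Let $E'$ be the conditional expectation of $A^k(VH)$ onto $G_k(\Gamma')$. At the vertex $b$ it is the normalized trace over $\bigoplus_aV_a\otimes H_{ab}$. To compute $E'\varphi(x)$, apply (F2) to the box $z_kz_k^*$ with all strings left open. Then close its upper strings with $x$, and average over $a$ with weights proportional to $t_a\dim V_a$. We get
\begin{equation}\label{generic}
E'\varphi(x)=\sum_{\sigma,\sigma'}c_{\sigma\sigma'}\,\tau(x\sigma)\,\sigma'+o(1)\qquad(L\to\infty),
\end{equation}
where $\sigma$ and $\sigma'$ run over the diagrams in $\TL_k$ and the $c_{\sigma\sigma'}$ are scalars. The error is uniform in $V$ and in $\|x\|\leq1$, since only finitely many traces are involved.

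\section{The existence theorem}

In this section $\delta=\delta'=q+q^{-1}\geq2\sqrt2$ with $0<q<1$, so that $q\leq\sqrt2-1$. We work in the categories of (F1). Let $f_n$ be the Jones-Wenzl projection on $n$ strings, and let $X_n$ and $Y_n$ be its ranges in $X^n$ and $Y^n$. Put $d_n=\Tr f_n$. Then $d_{n-1}\leq q^2d_{n+1}$.

For a unitary $u:XH\to HY$ put
\[ m(u)=\delta^{-1}\re\la u,u^\vee\ra,\qquad\text{so that}\qquad\|u-u^\vee\|_2^2=2\delta(1-m(u)). \]
Such unitaries exist. Indeed, for a letter $c:XH\to HY$, the $k$-th moments of $c^*c$ and $cc^*$ are $\delta^{k+1}$ times the Catalan numbers. These operators therefore have no kernel, and the polar part of $c$ is unitary. We will show that $\sup m(u)=1$, where any finite number of letters is allowed.

Fix $u$, put $m=m(u)$, and let $w$ be the mirror image of $u$. Unitarity reads $w^i_lu^j_l=\delta^{ij}$ and $u^i_lw^i_k=\delta_{lk}$. Consider a box $A$ that carries $f_n$ above and below. We call it \emph{unitary} if it is unitary as a map $HY_n\to X_nH$. This means that $AA^*$ with all lower strings joined, and $A^*A$ with all upper strings joined, are both $f_n$. For example, $w$ is unitary.

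\begin{lem}\label{words}
There are unitary boxes $A_n$ and $B_n$, $n\geq0$, in the same letters as $u$, such that
\[ \la wA_n,A_{n+1}\ra\geq\tfrac{1+m}{2}\,d_{n+1}\qquad\text{and}\qquad\la B_nw,B_{n+1}\ra\geq\tfrac{1+m}{2}\,d_{n+1}. \]
\end{lem}

\begin{proof}
Put $A_0=1$ and $A_1=w$. Given $A_n$, the juxtaposition $W=wA_n$ is a unitary from $H(Y_{n+1}\oplus Y_{n-1})$ to $(X_{n+1}\oplus X_{n-1})H$. Let $W_+$ and $W_-$ be its diagonal corners. By cancellation in a finite von Neumann algebra, $HY_{n+1}\cong X_{n+1}H$. So we can choose a unitary $A_{n+1}$ with $W_+=A_{n+1}|W_+|$, and then $\la W,A_{n+1}\ra=\Tr|W_+|$.

There is an off-diagonal corner $\gamma$ of $W$ with $W_+^*W_+=1-\gamma^*\gamma$ and $W_-W_-^*=1-\gamma\gamma^*$. Consequently
\begin{equation}\label{corners}
d_{n+1}-\Tr|W_+|=d_{n-1}-\Tr|W_-|\leq d_{n-1}-\re\la W_-,A_{n-1}\ra.
\end{equation}
The box $W_-$ is $d_{n-1}/d_n$ times $wA_n$ with its first two upper strings joined and its first two lower strings joined. Moving $w$ around the trace gives
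\begin{equation}\label{turn}
\la W_-,A_{n-1}\ra=\frac{d_{n-1}}{d_n}\la A_n,uA_{n-1}\ra.
\end{equation}

Let $a$, $x$ and $x'$ be the boxes $A_n$, $wA_{n-1}$ and $uA_{n-1}$, each with $f_n$ attached above and divided by $\sqrt{d_n}$. In an inner product of two of the boxes $x,x'$, the factor $A_{n-1}$ cancels by unitarity. What remains of $f_n$ is its partial trace $d_n/\delta$. So $a$, $x$ and $x'$ are unit vectors, and $\re\la x,x'\ra=m$.

Put $\alpha_n=\|a-x\|_2$. By \eqref{corners} and \eqref{turn}, $d_{n+1}\alpha_{n+1}^2\leq d_{n-1}\|a-x'\|_2^2$. The triangle inequality gives
\[ \alpha_{n+1}\leq q\big(\alpha_n+\sqrt{2(1-m)}\big),\qquad\alpha_1=0. \]
Hence $\alpha_n\leq\frac{q}{1-q}\sqrt{2(1-m)}\leq\sqrt{1-m}$ for all $n$, which is the first inequality. For $B_n$, rotate all pictures in this proof by $180$ degrees.
\end{proof}

We use these boxes to perturb $u$. For a box $\eta$ with one upper and one lower string put $(\Theta\eta)^i_k=w^i_l\,\eta^j_l\,w^j_k$. Let $c$ be a new letter with two lower strings. If $A$ has $n+1$ strings on each side and $B$ has $n\geq1$, define
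\[ \eta(A,B)^i_k=A^{i\,j_1\cdots j_n}_{l_1\cdots l_{n-1}\,a\,b}\;c_{b\,a}\;B^{j_n\cdots j_1}_{l_{n-1}\cdots l_1\,k}. \]
Then $\Theta\eta(A,B)=\eta(wA,Bw)$. Put $\eta_n=\eta(A_{n+1},B_n)$, regarded as a map $HY\to XH$, and put $C_n=d_{n+1}/d_{n-1}\geq1$. Let $\EE_0$ be the conditional expectation that integrates out $c$.

\begin{lem}\label{waves}
For $n,k\geq1$ the following hold.
\begin{enumerate}[(a)]
\item $\EE_0(\eta_n\eta_k^*)$ and $\EE_0(\eta_k^*\eta_n)$ equal $(C_n/\delta)1$ if $k=n$, and vanish otherwise.
\item $\la\Theta\eta_n,\eta_k\ra=0$ unless $k=n+1$, and $\la\Theta\eta_n,\eta_{n+1}\ra\geq\big(\frac{1+m}2\big)^2C_{n+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
In each expression $c$ must be paired with $c^*$. The boxes between them are replaced by their Wick expectation, which lies in $\TL\otimes\TL$. No nonzero Temperley-Lieb morphism joins two different Jones-Wenzl projections. This gives the vanishing in (a). It also gives the vanishing in (b), because the $n+1$ upper strings of $B_nw$ in $\Theta\eta_n$ are all attached to $A_{n+1}$ and so carry $f_{n+1}$.

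Suppose that $A'$ and $B'$ carry $f_{n+1}$ and $f_n$, respectively, on both sides. Then
\[ \EE(A'^*A)=d_{n+1}^{-2}\la A,A'\ra f_{n+1}\otimes f_{n+1},\qquad\EE(BB'^*)=d_n^{-2}\la B,B'\ra f_n\otimes f_n. \]
In $\la\eta(A,B),\eta(A',B')\ra$ the resulting upper diagram has value $d_{n+1}$. The lower diagram consists of $f_{n+1}$ and $f_n$ sharing $n-1$ strings, and has value $d_{n+1}d_n/d_{n-1}$. Thus
\[ \la\eta(A,B),\eta(A',B')\ra=\frac{\la A,A'\ra\la B,B'\ra}{d_nd_{n-1}}. \]
This shows that $\|\eta_n\|_2^2=C_n$. Together with Lemma \ref{words}, it proves (b).

In $\EE_0(\eta_n\eta_n^*)$ all lower strings of $A_{n+1}A_{n+1}^*$ end up joined. In $\EE_0(\eta_n^*\eta_n)$ all upper strings of $B_n^*B_n$ end up joined. By unitarity both are Temperley-Lieb elements on one string, hence scalars. Their traces equal $C_n$.
\end{proof}

Let $\eta=\sum_{n=1}^R(-1)^n\eta_n$, let $h=\eta u+u^*\eta^*\in\End(XH)$, and let $u_s=ue^{ish}$. The norm of $h$ is bounded in terms of $R$ and $\delta$ alone. The form $\beta(\xi,\xi')=\la\xi,\xi'^\vee\ra$ is symmetric and bilinear. Terms of odd degree in $c$ have trace zero, so
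\[ \delta\big(m(u_s)-m\big)=-s^2\re\beta(uh,uh)-s^2\re\beta(uh^2,u)+O_{R,\delta}(s^3). \]
Lemma \ref{waves}(a) gives $\EE_0(h^2)=2\delta^{-1}\|\eta\|_2^2$, and therefore $\re\beta(uh^2,u)=2m\|\eta\|_2^2$. Next, $uh=u\eta u+\eta^*$, and only the cross terms pair $c$ with $c^*$. Moving one copy of $u$ around the trace gives $\beta(uh,uh)=2\la\eta,\Theta\eta\ra$. By Lemma \ref{waves}(b),
\[ -\la\eta,\Theta\eta\ra\geq\Big(\frac{1+m}{2}\Big)^2\big(\|\eta\|_2^2-d_2\big). \]
Since $\|\eta\|_2^2\geq R$, we arrive at
\[ \delta\big(m(u_s)-m\big)\geq2s^2\Big(\frac{(1-m)^2}{4}R-d_2\Big)-O_{R,\delta}(|s|^3). \]

Suppose that $m_*=\sup m(u)<1$. Fix $R$ with $(1-m_*)^2R/4\geq d_2+1$, and then fix a small $s>0$. Every $m(u)$ can now be increased by the same positive amount, which is impossible. So $m_*=1$. With Kaplansky's density theorem, we have obtained:

\begin{theo}\label{poly}
Let $\delta\geq2\sqrt2$ and $\ve>0$. There is a planar polynomial $p:XH\to HY$ for which $\|p^*p-1\|_2$, $\|pp^*-1\|_2$ and $\|p-p^\vee\|_2$ are less than $\ve$. By continuity, the same bounds hold for all pairs of loop values close enough to $(\delta,\delta)$.
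\end{theo}

\begin{proof}[Proof of Theorem \ref{converse}]
For the first assertion take $\Gamma_n=\Gamma$ and $\delta=\delta_\Gamma$. For the second put $\delta=\sqrt\lambda$. By Shearer's theorem \cite{She}, every real number $\geq\sqrt{2+\sqrt5}$ is a limit of norms of trees, so we can take trees $\Gamma_n$ whose norms converge to $\delta$ as fast as we wish.

Theorem \ref{poly} and (F2) provide $\ve_n$-connections from $\Gamma_n$ to $\Gamma_{n+1}$. By \eqref{generic} we may assume that $E'\varphi_n$ maps the unit ball of $A_n^k$ to within $\ve_n$ of $\TL_k$ for all $k\leq n$. Now apply Proposition \ref{limit}.
\end{proof}

\section{A family of $A_\infty$ subfactors}

For the rest of the paper $\lambda=\delta^2$ is as in Theorem \ref{main}. We use the same symbol for a graph and for its even-by-odd inclusion matrix.

\subsection{The graphs}

\begin{lem}\label{graphs}
There are graphs $\Lambda_n$ and a number $\theta<1$ such that $\|\Lambda_n\|^2\to\lambda-6$, and all other eigenvalues of $\Lambda_n\Lambda_n^t$ are at most $\theta\|\Lambda_n\|^2$.
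\end{lem}

\begin{proof}
If $\lambda-6$ is the squared norm of a graph, in particular if it is an integer, a constant sequence works. Otherwise write $\lambda-6=9+j+\rho$, with an integer $j\geq0$ and $0<\rho<1$. Adding a leaf at every even vertex adds $1$ to $\Lambda\Lambda^t$, so we may assume $j=0$.

By \cite{MSS} there are $3$-regular bipartite Ramanujan graphs with arbitrarily many even vertices. For these, $\Lambda\Lambda^t=9J+T$, where $J$ is the projection onto the constants and $0\leq T\leq8$. Attach a leaf at the even vertices one at a time. This adds a diagonal projection $P$. The top eigenvalue $x$ rises from $9$ to $10$, while the second eigenvalue stays at most $9$.

Suppose that $x\geq9+\rho$, and let $v$ be the positive unit eigenvector. Then $v=9\sum_{k\geq0}x^{-k-1}(T+P)^kJv$. The series converges geometrically in $\ell^2$. Each term tends to $0$ in $\ell^\infty$ as the graph grows, uniformly in $P$. So $\|v\|_\infty\to0$. The last leaf raised $x$ by at most $\|v\|_\infty^2$. Hence it suffices to stop as soon as $x\geq9+\rho$.
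\end{proof}

Let $\Gamma_n$ be $\Lambda_n$ with six new leaves, labelled $1,\dots,6$, at each even vertex. Then $\delta_{\Gamma_n}^2\to\lambda$. Permutations of the labels act on $A^k(V)$ by trace-preserving automorphisms.

For $S\sst\{1,\dots,6\}$, let $P_k(S)\sst G_k(\Gamma_n)$ be spanned by the following \emph{labelled diagrams}. Take a diagram in $\TL_k$, and label some of its shaded regions bounded by a single string with elements of $S$. The label $i$ restricts the odd vertex of that region to be a leaf with label $i$. Thus $P_k(\emptyset)=\TL_k$.

Let $\Gamma_n\setminus S$ be $\Gamma_n$ without the leaves labelled by $S$. Restricting any shaded region to the leaves labelled $i$ gives a multiple of the diagram in which that region is broken up into one-string regions labelled $i$. So there is a triangular change of spanning set, with nonzero diagonal, from the labelled diagrams to those whose unlabelled part is evaluated in $\Gamma_n\setminus S$.

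Take $S=\{1,\dots,6\}$. The Gram matrix of the second spanning set is then block diagonal, and its blocks are multiples of Temperley-Lieb Gram matrices at the loop value $\|\Lambda_n\|>2$. We conclude that
\begin{equation}\label{gram}
\text{the Gram matrices of the labelled diagrams converge to an invertible matrix.}
\end{equation}

\subsection{The connections}

Write $\Gamma=\Gamma_n$ and $\Gamma'=\Gamma_{n+1}$. Put $\Gamma^0=\Gamma\setminus\{1,\dots,5\}$ and $\Gamma'^0=\Gamma'\setminus\{2,\dots,6\}$. Their squared norms tend to $\lambda-5\geq8$. Their Perron-Frobenius vectors agree with $t$ and $t'$ on even vertices, and are proportional to them on the remaining odd vertices.

Apply Theorem \ref{poly} at the loop value $\sqrt{\lambda-5}$. After passing to a subsequence of the graphs, (F2) gives connections $(H^0,z^0)$ from $\Gamma^0$ to $\Gamma'^0$ of any large size $L$, whose error is as small a multiple of $\ve_n$ as we wish. By the prime number theorem, we can take the dimensions of the even spaces $H^0_{ab}$ to be distinct primes.

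Let $G=\mathrm{PSL}_2(\Z)=\Z/2*\Z/3$, with free generators $g_2$ and $g_3$. On an even space $H^0_{ab}$ of dimension $p$, let $G$ act by the Steinberg representation of $\mathrm{PSL}_2(\mathbb F_p)$. This is the irreducible representation on the functions with sum zero on the projective line. Its normalized character tends to the regular character of $G$ as $p\to\infty$.

For $i,j\in\{1,2\}$, let $u_{ij}$ be the spectral projection of $g_2$ for $(-1)^{j-i}$. For $i,j\in\{3,4,5\}$, let $u_{ij}$ be the spectral projection of $g_3$ for $\zeta^{j-i}$, where $\zeta$ is a primitive cube root of unity. Put $u_{ij}=0$ otherwise. This is the modular magic unitary of \cite{BN}.

We extend $(H^0,z^0)$ to $\Gamma$ and $\Gamma'$. To the leaf $i$ at $a$ and the leaf $j+1$ at $b$, for $1\leq i,j\leq5$, assign the space $u_{ij}H^0_{ab}$. Add to $z^0$ the canonical unitaries
\[ \bigoplus_iu_{ij}H^0_{ab}\to H^0_{ab}\qquad\text{and}\qquad H^0_{ab}\to\bigoplus_ju_{ij}H^0_{ab}. \]
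Their blocks are adjoint to one another. The factors introduced by bending are $1+o(1)$ on these blocks, and they change by a factor $1+o(1)$ on the blocks of $z^0$, as the norms of the two graphs approach each other. So we obtain an $\ve_n$-connection $(H,z)$ of size $L$. We call it an \emph{atom}.

Let $r\in G_2(\Gamma)$ be the Jones-Wenzl projection $f_2$ of the subgraph $\Gamma^0$, and let $r'$ be that of $\Gamma'^0$. Then $E_{A^0}(r)=\tau(r)=\|\Lambda_n\|^2/\delta_\Gamma^2$, and $\varphi(r)=r'+O(\ve_n)$.

\begin{lem}\label{atoms}
Fix $k$. As $L\to\infty$, the following hold up to $o(1)$ in probability, uniformly in $V$ and in the contraction $x\in A^k(V)$.
\begin{enumerate}[(a)]
\item $E'\varphi(x)\in P_k(\{2,\dots,6\})$.
\item $E'\varphi(x)$ is fixed by $(2\,3)$ and $(4\,5\,6)$. It does not change when $(1\,2)$ or $(3\,4\,5)$ is applied to $x$.
\item If $k=2$ and $x=rxr$, then $E'\varphi(x)=\tau(x)g$ for a fixed Temperley-Lieb element $g$ of $\Gamma'^0$, and $g=r'/\tau(r)+O(\ve_n)$.
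\end{enumerate}
\end{lem}

\begin{proof}
Repeat the derivation of \eqref{generic}, keeping fixed the positions and labels at which the upper and lower loops visit the five distinguished leaves. Each such visit inserts some $u_{ij}$ into the word. The limit distribution of the $u_{ij}$ is the same at all $(a,b)$. By (F2), the remaining lower strings therefore form a Temperley-Lieb element of $\Gamma'^0$. This proves (a).

Each permutation in (b) multiplies $g_2$ or $g_3$ by a root of unity. This leaves the regular character unchanged.

In (c) only $z^0$ is involved, and $\tau(x\sigma)$ is a fixed multiple of $\tau(x)$ for both diagrams $\sigma$ of $\Gamma^0$. The value of $g$ is found by taking $x=r$.
\end{proof}

\subsection{The parameters}

Put $\Omega=\prod_{n\geq0}\{0,1\}^{2^n}$ and $R_n=2^{2^{n^2}}$. Level $n$ has \emph{slots} numbered $0,\dots,2^n$. For each slot we choose one \emph{large} atom of size $R_nL_n$ and $R_n$ \emph{small} atoms of size $L_n$.

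Given $\omega\in\Omega$, let $H_n$ be the direct sum of the following atoms. From slot $0$, and from each slot $j$ with $\omega_n(j)=0$, take the large atom. From every other slot take all the small atoms. Let $I_n$ be the set of atoms selected, so that $H_n=\bigoplus_{\alpha\in I_n}H^\alpha$.

The atoms are chosen level by level, independently of $\omega$. Put $\eta_n=\ve_n/|\Gamma_{n+1}|^2$, where $|\cdot|$ counts vertices. We take $L_n$ so large that the following hold.
\begin{enumerate}[(i)]
\item An atom of size $L$ has $\dim H_{ab}=(1\pm\eta_n)Lt_at'_b$ for even $a,b$.
\item Lemma \ref{atoms} holds with error $\eta_n$ for $k\leq n+2$, for each atom and each $H_n$.
\item All primes used at level $n$ are distinct, and exceed $4(\dim V_n)^2+1$ for every $\omega$.
\end{enumerate}
Let $N_\omega\sst M_\omega$ be the limit constructed in Section 2.

\begin{prop}\label{tlj}
$N_\omega\sst M_\omega$ is a hyperfinite $A_\infty$ subfactor of index $\lambda$.
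\end{prop}

\begin{proof}
Let $(g_n)$ be as in Proposition \ref{limit}, so that $g_{n+1}-E'\varphi_n(g_n)\to0$. By Lemma \ref{atoms}, $g_n$ is asymptotically in $P_k(\{2,\dots,6\})$, and asymptotically fixed by $(2\,3)$ and $(4\,5\,6)$.

Let $\sigma$ be $(1\,2)$ or $(3\,4\,5)$. The map $E'\varphi_n$ sends $\frac12(g_n+\sigma g_n)$ to $g_{n+1}+o(1)$, which has $2$-norm $\|g_n\|_2+o(1)$. Hence $\|\frac12(g_n+\sigma g_n)\|_2\geq\|g_n\|_2-o(1)$, and so $\sigma g_n-g_n\to0$.

The four permutations generate a transitive group. By \eqref{gram}, the coefficient in $g_n$ of every diagram that carries a label tends to $0$. So Proposition \ref{limit} applies.
\end{proof}

\section{Central sequences}

Fix $\omega$ and omit it from the notation. Let $D_n=\ell^\infty(I_n)\sst A_{n+1}$ be spanned by the projections onto the atoms. Let $D$ be generated by all the $D_n$, and define $D_{<n}$ and $D_{\geq n}$ in the same way. We call a bounded sequence $(y_j)$ in $N$ \emph{central} if $\|[y_j,x]\|_2\to0$ for all $x\in M$.

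The algebra $D_{\geq n}$ commutes with $\psi_n(A_n^k)$. So every bounded sequence $y_j\in D_{\geq j}$ is central. We will prove that every central sequence approaches $D$. In this section, constants depend only on $\lambda$ and $\theta$.

\begin{lem}\label{gap}
Let $m_l\in A^1_n$ be finitely many self-adjoint elements with $\sum\|m_l\|^2\leq2\lambda$. For $y\in A_{n+1}$ put
\[ \Delta_n(y)=y-\sum_l\varphi_n(m_l)\,ye_1\,\varphi_n(m_l)\in A_{n+1}^2. \]
If $\|y\|\leq4$ and $y\perp A_n\vee D_n$, then $\|y\|_2^2\leq C\big(\|\Delta_n(y)\|_2^2+\ve_n\big)$.
\end{lem}

\begin{proof}
Write $V=V_n$ and $H=H_n$, and let $\kappa:V\to VXX$ be the normalized cup. In $\End(VXXH)$ put
\[ \iota(y)=z_2^*(y\otimes1_{YY})z_2,\qquad S(y)=\sum_l(m_l\kappa\otimes1_H)\,y\,(m_l\kappa\otimes1_H)^*. \]
We normalize the trace as in $A_{n+1}^2$. Both maps are bounded for $\|\cdot\|_2$. As in Lemma \ref{approx},
\[ \|\Delta_n(y)\|_2=\|\iota(y)-S(y)\|_2+O(\ve_n). \]

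We have $L^2(A_{n+1})=\bigoplus_{a,a'}\mathcal P_{aa'}\otimes\mathcal K_{aa'}$, where
\[ \mathcal P_{aa'}=\Hom(V_{a'},V_a),\qquad\mathcal K_{aa'}=\bigoplus_b\Hom(H_{a'b},H_{ab}), \]
and the summand $b$ has weight proportional to $t'_b$. The group $G$ acts on $\mathcal K=\bigoplus\mathcal K_{aa'}$ by conjugation. By (iii), its fixed vectors are spanned by the identities of the spaces $H^\alpha_{ab}$. Write $y=y'+y''$, where $y'$ is the conditional expectation of $y$ onto the fixed point algebra.

\emph{Estimate of $y''$.} Let $i,i'$ both lie in $\{1,2\}$ or both in $\{3,4,5\}$. Consider the matrix entry that corresponds to the paths from $a$ to its leaf $i$ and back, and from $a'$ to its leaf $i'$ and back.

This entry of $\iota(y)$ is $Q(y)=\sum_ju_{ij}yu_{i'j}$. The operator $Q$ acts on $\mathcal K$ and is a spectral projection of $\Ad g_2$ or $\Ad g_3$. All their spectral projections occur in this way. The same entry of $S(y)$ is
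\[ B(y)=\delta_{\Gamma_n}^{-2}\sum_lm_l(a,i)\,y\,m_l(a',i'), \]
where $m_l(a,i)\in\End(V_a)$ is the component of $m_l$ at the leaf. The operator $B$ acts on $\mathcal P=\bigoplus\mathcal P_{aa'}$ and is self-adjoint. Regard $y''$ as an operator $Z:\overline{\mathcal P}\to\mathcal K\ominus\mathcal K^G$. Then
\[ \|QZ-ZB^t\|_{\rm HS}\leq C\|\iota(y)-S(y)\|_2. \]
Taking the absolute value of a self-adjoint matrix does not increase the Hilbert-Schmidt norms of its commutators. Apply this to $\left(\begin{smallmatrix}0&Z\\Z^*&0\end{smallmatrix}\right)$ and $Q\oplus B^t$. For $\rho=|Z^*|$ we obtain
\[ \|g_2\rho g_2^{-1}-\rho\|_{\rm HS}+\|g_3\rho g_3^{-1}-\rho\|_{\rm HS}\leq C\|\iota(y)-S(y)\|_2. \]

The action of $G$ factors through a congruence quotient. By Selberg's theorem, these quotients have a uniform spectral gap \cite[Section 4.4]{Lub}. So the $G$-average $\bar\rho$ of $\rho$ satisfies $\|\rho-\bar\rho\|_{\rm HS}\leq C\|\iota(y)-S(y)\|_2$.

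A nontrivial representation of $\mathrm{PSL}_2(\mathbb F_p)$ has dimension at least $(p-1)/2$. By (iii), every eigenvalue of $\bar\rho$ has multiplicity at least $2\dim\mathcal P$, while $\rho$ has rank at most $\dim\mathcal P$. Thus
\[ \|\bar\rho\|_{\rm HS}^2\leq\frac{(\Tr\rho)^2}{2\dim\mathcal P}\leq\frac12\|\rho\|^2_{\rm HS}. \]
Since $\|\rho\|_{\rm HS}=\|y''\|_2$, it follows that
\begin{equation}\label{first}
\|y''\|_2\leq C\|\iota(y)-S(y)\|_2.
\end{equation}

\emph{Estimate of $y'$.} The element $y'$ commutes with $D_n$, so we may work on one atom at a time. There $y'=\sum_bF_b1_b$, with $F_b\in A_n$ and $1_b$ the projection onto the vertex $b$. The orthogonality assumption and (i) give $\sum_bt_b'^2F_b=O(\ve_n)$.

Similarly $rS(y')r=\sum_cJ_c1^c$, where $J_c\in rA_n^2r$ and $1^c$ selects the final vertex $c$ in $\Gamma_{n+1}$. Note that $1_b1^c\in G_2(\Gamma_{n+1})$. By Lemma \ref{atoms}(c),
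\[ \la rS(y')r,\iota(y')\ra=\sum_{b,c}\tau(J_cF_b^*)\,\tau(g1_b1^c)+O(\ve_n). \]
Up to $O(\eta_n)$ we have $\tau(g1_b1^c)=t'_bt'_cK_{bc}$. Here $K$ is a matrix within $O(\ve_n)$ of $\Lambda_{n+1}\Lambda_{n+1}^t/\|\Lambda_{n+1}\|^2$ in operator norm. Also $\|E_{A_n}(J_c)\|_2\leq\tau(r)^{1/2}\|J_c\|_2$. Lemma \ref{graphs} now gives
\[ |\la rS(y')r,\iota(y')\ra|\leq\theta\,\tau(r)^{1/2}\|y'\|_2\,\|rS(y')r\|_2+O(\ve_n). \]
On the other hand $\|r\iota(y')r\|_2^2=\tau(r)\|y'\|_2^2+O(\ve_n)$, because $r'$ commutes with $y'$. Therefore
\begin{equation}\label{second}
\|\iota(y')-S(y')\|_2^2\geq(1-\theta^2)\tau(r)\|y'\|_2^2-O(\ve_n).
\end{equation}
Since $\iota-S$ is bounded, \eqref{first} and \eqref{second} prove the lemma.
\end{proof}

Let $\nu_n$ be the probability measure on $I_n$ that is proportional to the sizes of the atoms. On $\mathcal C_n=A_n\vee D=A_n\otimes D_{\geq n}$, the trace of $N$ has density $1+O(\ve_n)$ with respect to the product of the trace of $A_n^0$ and $\prod_{j\geq n}\nu_j$. Each atom at level $j$ is itself an $\ve_j$-connection. Hence the estimates of Section 2 remain valid when $\psi_n$ is extended to $A_n^k\otimes D_{\geq n}$ by $\psi_n(x\otimes d)=\psi_n(x)d$.

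\begin{prop}\label{central}
Every central sequence $(y_j)$ satisfies $\|y_j-E_D(y_j)\|_2\to0$.
\end{prop}

\begin{proof}
Let $\eta>0$. Since $M$ is hyperfinite and $M'\cap M^2=\C$, there is a finite group of unitaries $v\in M$ for which the average of $\lambda ve_1v^*$ is within $\eta/2$ of $1$ in $\|\cdot\|_2$. We have
\[ \tfrac12(ve_1v^*+v^*e_1v)=(\re v)e_1(\re v)+(\im v)e_1(\im v). \]
So for every large $n$ there are self-adjoint $m_l\in A_n^1$ with $\sum\|m_l\|^2\leq2\lambda$ such that
\[ \Delta(y)=y-\sum_l\psi_n(m_l)\,ye_1\,\psi_n(m_l) \]
satisfies $\|\Delta(1)\|_2\leq\eta$.

Let $y\in N$ be a contraction. Put $y^{(n-1)}=E_{\mathcal C_n}(y)$, and put $y^{(k)}=E_{\mathcal C_{k+1}}(y)-E_{\mathcal C_k}(y)$ for $k\geq n$. Define $\Delta_k$ using the images of the $m_l$ in $A_k^1$. Then $\Delta(y^{(k)})$ is within $O(\ve_k)$ of $w_k=\psi_{k+1}(\Delta_k(y^{(k)}))$. Likewise $\Delta(y^{(n-1)})$ is within $O(\ve_n)$ of the image $w_{n-1}$ of a bounded element of $A_n^2\otimes D_{\geq n}$.

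Up to $O(\ve_k)$, the element $y^{(k)}$ is orthogonal to $\mathcal C_k$ for the product trace on $\mathcal C_{k+1}$. Applying Lemma \ref{gap} pointwise over $D_{\geq k+1}$ gives
\[ \|y^{(k)}\|_2^2\leq C(\|w_k\|_2^2+\ve_k)\qquad(k\geq n). \]
By Lemma \ref{approx}, for bounded $x\in A_k^2\otimes D_{\geq k}$ the inner product $\la w_k,\psi_k(x)\ra$ is within $O(\ve_k)$ of the inner product of $y^{(k)}$ with an element of $\mathcal C_k$. Hence $\la w_k,w_i\ra=O(\ve_k)$ for $i<k$. Summing over $k$ yields
\[ \|y-E_{\mathcal C_n}(y)\|_2^2\leq C\Big(\|\Delta(y)\|_2^2+\sum_{k\geq n}(k+1)\ve_k\Big). \]

Now let $(y_j)$ be a central sequence of contractions. Then $\limsup_j\|\Delta(y_j)\|_2\leq\eta$, and $y_j$ asymptotically commutes with $A_{n+1}$. By (i), averaging a contraction of $\mathcal C_n$ over the unitaries of $A_{n+1}$ gives an element within $O(\ve_n)$ of $D$. Let $n\to\infty$ and then $\eta\to0$.
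\end{proof}

\section{Proof of the main theorem}

We have $D=L^\infty(Z,\nu)$, where $(Z,\nu)=\prod_n(I_n,\nu_n)$. A \emph{tail map} is a map between subsets of $Z$ that replaces one initial word by another word of the same length. Tail maps generate an ergodic nonsingular equivalence relation $\mathcal R_\omega$.

\begin{prop}\label{oe}
If $N_\omega\sst M_\omega$ and $N_{\tilde\omega}\sst M_{\tilde\omega}$ are stably isomorphic, then $\mathcal R_\omega$ and $\mathcal R_{\tilde\omega}$ have isomorphic restrictions to sets of positive measure.
\end{prop}

\begin{proof}
By symmetry we may assume that the second subfactor is $pNp\sst pMp$, where $N\sst M$ is the first. Let $\tilde D=L^\infty(\tilde Z)\sst pNp$ be its abelian subalgebra.

Every central sequence of the corner is the compression of a central sequence of $N\sst M$. By Proposition \ref{central}, for large $n$ all unitaries of $\tilde D_{\geq n}$ are uniformly close to the unit ball of $Dp$. In the same way, the compressions by $p$ of the unitaries of $D_{\geq n}$ are uniformly close to $\tilde D$.

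We use Popa's intertwining theorem \cite[Section 2]{Pop}. In particular it says that, if $\|E_B(v)\|_2$ is bounded below on the unitaries $v$ of a subalgebra $A$, then some nonzero partial isometry intertwines a corner of $A$ into a corner of $B$. We apply it in both directions, and then cut by minimal projections of $\tilde D_{<n}$ and $D_{<n}$.

This gives a nonzero partial isometry $v\in pN$ and a map $f$ from a subset of $Z$ to $\tilde Z$ such that $xv=v(x\circ f)$ for $x\in\tilde D$. We say that $v$ has \emph{type} $f$, and we take the domain of $f$ to be the support of $E_D(v^*v)$. We also get a nonzero $\tilde v\in Np$ whose type $\tilde f$ maps a subset of $\tilde Z$ to $Z$.

Each element of $\bigcup A_n$ is a sum of elements whose types are tail maps. So the type of any element of $N$, relative to $D$ on both sides, has its graph in $\mathcal R_\omega$ almost everywhere. The corresponding statement holds for $pNp$.

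Since $pNp$ is a factor, $\tilde vav\neq0$ for some $a\in pNp$ whose type $\gamma$ is a tail map. So $\tilde f\gamma f$ agrees with a tail map on a set of positive measure, and $f$ is injective there. After cutting down $v$, we may assume that $f:Z_1\to\tilde Z_1$ is a nonsingular isomorphism.

Next, the center of $D'\cap N$ is $D$. Indeed, the expectation of a central element onto $\mathcal C_n$ is a function $h_n(\zeta,a)$ of $\zeta\in Z$ and a vertex $a$. By (i), $h_n(\zeta,a)=\sum_bt_b'^2h_{n+1}(\zeta,b)+O(\ve_n)$. So the dependence on $a$ disappears in the limit.

Consequently $v^*v\in D'\cap N$ has central support $1_{Z_1}$. Let $\gamma$ be a tail map between subsets of $Z_1$ of positive measure. Take a nonzero element of type $\gamma$, and multiply it on both sides by suitable elements of $D'\cap N$. This gives an element $a$ of type $\gamma$ with $vav^*\neq0$. Then $f\gamma f^{-1}$ has its graph in $\mathcal R_{\tilde\omega}$ on a set of positive measure. Since the domain of $\gamma$ was arbitrary, $f$ maps $\mathcal R_\omega|_{Z_1}$ into $\mathcal R_{\tilde\omega}$. The same argument applies to $v^*$ and $f^{-1}$.
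\end{proof}

Connes' invariant $T(\omega)$ is the set of real numbers $s$ for which the $is$-th power of the Radon-Nikodym cocycle of $\mathcal R_\omega$ is a coboundary. By Proposition \ref{oe}, it depends only on the stable isomorphism class of the subfactor. By \cite[Section 1.3]{Con}, $s\in T(\omega)$ if and only if
\[ \sum_n\Big(1-\Big|\sum_\alpha\nu_n(\alpha)^{1+is}\Big|\Big)<\infty. \]
Let $x_n(\omega)$ be the proportion of slots at level $n$ from which small atoms are taken. The criterion becomes
\[ T(\omega)=\Big\{s:\ \sum_nx_n(\omega)\big(1-x_n(\omega)\big)\,|1-R_n^{is}|^2<\infty\Big\}. \]

For an infinite set $K\sst\mathbb N$ put $s_K=\frac{\pi}{\log2}\sum_{j\in K}2^{-j^2}$. Up to $O(4^{-n})$, the number $R_n^{is_K}$ equals $-1$ for $n\in K$ and $1$ for $n\notin K$. Hence
\begin{equation}\label{T}
s_K\in T(\omega)\quad\Longleftrightarrow\quad\sum_{n\in K}x_n(\omega)\big(1-x_n(\omega)\big)<\infty.
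\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ run over an almost disjoint family of continuum many infinite sets. Choose $\omega^K$ with $x_n\in[\frac13,\frac23]$ for $n\in K$ and $x_n=0$ otherwise. By Proposition \ref{tlj} and \eqref{T}, we get continuum many pairwise stably nonisomorphic $A_\infty$ subfactors of index $\lambda$.

For the first assertion we normalize our family. Let $W_n(\omega)=\sum_at_a\dim(V_n)_a$. Then $W_{n+1}=(1\pm\ve_n)(2^n+1)R_nL_nW_n$. So $c(\omega)=\lim_nW_n(\omega)/W_n(0)$ exists and lies in $[\frac12,2]$. Let $\mathcal S_\omega$ be the reduction of $N_\omega\sst M_\omega$ by a projection of $N_\omega$ of trace $1/(2c(\omega))$. The traces of words in our generators are limits of locally constant functions of $\omega$. Thus $\omega\mapsto\mathcal S_\omega$ can be taken to be Borel.

Let $\mathcal I\sst\Omega$ be the summable ideal, consisting of those $\omega$ with $\sum_n2^{-n}\sum_j\omega_n(j)<\infty$. Suppose that $\omega-\tilde\omega\in\mathcal I$ modulo $2$. Let $p\in D$ be the indicator of the sequences that use only slots on which $\omega$ and $\tilde\omega$ agree. It is nonzero, because slot $0$ is always allowed and the excluded proportions are summable.

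The reduction of either subfactor by $p$ is the limit built from the common atoms. If $W_n^0$ denotes the weight of that system, then $\tau_\omega(p)=\lim_nW^0_n/W_n(\omega)$. So $c(\omega)\tau_\omega(p)=c(\tilde\omega)\tau_{\tilde\omega}(p)$. Therefore $\mathcal S_\omega$ and $\mathcal S_{\tilde\omega}$ are amplifications of one subfactor by the same number, and are isomorphic.

The translation action of $\mathcal I$ on $\Omega$ is turbulent. Hjorth's theorem then says that every Borel map from $\Omega$ to countable structures that sends $\mathcal I$-equivalent points to isomorphic structures sends a comeager set into a single isomorphism class; see \cite[Chapter 3]{Hjo} for both facts.

Suppose that isomorphism or stable isomorphism were classifiable by countable structures. Then $T(\omega)$ would be constant on a comeager set $\Omega_0$. Choose $\omega\in\Omega_0$ for which $K=\{n:x_n(\omega)=0\}$ is infinite. Next choose $\tilde\omega\in\Omega_0$ with $x_n(\tilde\omega)\in[\frac13,\frac23]$ for infinitely many $n\in K$. Both choices are possible, since both conditions are comeager. By \eqref{T}, $s_K$ lies in $T(\omega)$ but not in $T(\tilde\omega)$. This is a contradiction.
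\end{proof}

\begin{rem}\label{limits}
The bound $8$ is used only through the inequality $\frac q{1-q}\leq\frac1{\sqrt2}$ in Lemma \ref{words}. The five leaves raise it to $13$. The bound $15$ comes from the use of $3$-regular Ramanujan graphs in Lemma \ref{graphs}. We have no reason to think that any of these bounds is optimal. In particular, our argument does not decide whether the conclusion of Theorem \ref{main} holds at the index $\frac{5+\sqrt{13}}2$ treated in \cite{BC}.
\end{rem}

\end{document}
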